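\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\rP}{\mathrm P}
\newcommand{\rE}{\mathrm E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Universality of critical wetting]{Gradient fields subject to a hard wall:\\ universality of critical wetting in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ginzburg--Landau field on $\Z^2$, with a general uniformly convex potential, above a hard wall which rewards each contact. We show that the wetting transition has the same critical behavior throughout this class. At distance $\tau$ above the critical point, the free energy and the contact density are $\exp(-(\kappa+o(1))/\tau)$, and the height is asymptotic to a multiple of $1/\tau$. At and below the critical point, the field in a box of side $N$ lies, in stochastic order, within $O(\log\log N)$ of the field subject to the hard wall alone. The proof combines an identity for the force exerted by the wall with quantitative homogenization, which reduces the field around a contact to a Brownian excursion.
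\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Setup, motivation and previous results}
Let $V:\mathbb R\to\mathbb R$ be even with $V(0)=0$. Assume that $V''$ is uniformly H\"older continuous and that $0<c_-\le V''\le c_+<\infty$. The Ginzburg--Landau, or gradient, field on a finite $\Lambda\subset\Z^2$ with boundary condition $b$ has law
\[
\rP^b_\Lambda(\dd h)\propto e^{-H(h)}\prod_{x\in\Lambda}\dd h_x,\qquad H(h)=\sum_e V(\nabla h(e)),\qquad h=b\ \text{ off }\Lambda,
\]
where the sum is over the edges meeting $\Lambda$. The choice $V(y)=y^2/2$ gives the discrete Gaussian free field (DGFF). For $\eps\ge0$, the \emph{wetting measure} is
\begin{equation}
\mu^\eps_\Lambda(\dd h)=\frac1{Z^\eps_\Lambda}e^{-H(h)}\prod_{x\in\Lambda}\big(1_{\{h_x>0\}}\dd h_x+\eps\,\delta_0(\dd h_x)\big),\qquad h=0\ \text{ off }\Lambda .
\end{equation}
Thus $\mu^0_\Lambda$ is the field subject to a hard wall, and $\eps$ rewards the \emph{contact set} $A=\{x\in\Lambda:h_x=0\}$. We write $\mu(G)$ for the mean of $G$ under $\mu$. With $\Lambda_N=[-N,N]^2\cap\Z^2$, the free energy, contact density and height are
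\[
f(\eps)=\lim_{N\to\infty}\frac1{|\Lambda_N|}\log\frac{Z^\eps_{\Lambda_N}}{Z^0_{\Lambda_N}},\qquad
\rho(\eps)=\lim_{N\to\infty}\mu^\eps_{\Lambda_N}(h_0=0),\qquad
m_N(\eps)=\mu^\eps_{\Lambda_N}(h_0).
\]
We put $m_\infty=\lim m_N$. The \emph{wetting transition} occurs at $\eps_c=\sup\{\eps:f(\eps)=0\}$.

A hard wall pushes the field to a height of order $\log N$. Bolthausen, Deuschel and Giacomin~\cite{BDG} found the leading constant for the DGFF, and Deuschel and Giacomin~\cite{DG} the order for general $V$. Fels, Hartung and Louidor~\cite{FHL1,FHL2} recently described this repulsion in fine detail on the binary tree, as a step towards gradient fields in the plane. Fels, Louidor and Wu~\cite{FLW} then found the order of the second term in the planar Gaussian hard-wall probability.

Wetting asks what it takes to overcome this repulsion. For the DGFF in dimension $d\ge3$ any reward suffices~\cite{BDZ}, and Giacomin and Lacoin~\cite{GL} found the critical behavior for a square well. In two dimensions, Caputo and Velenik~\cite{CV} proved that $\eps_c>0$. Velenik proved that the height is logarithmic for small $\eps$~\cite{V04}, and that the field is localized for $\eps>\eps_c$~\cite{V09}. The non-rigorous renormalization group analyses of Br\'ezin, Halperin and Leibler~\cite{BHL} and of Fisher and Huse~\cite{FH} predict, up to logarithmic corrections in the exponent, a correlation length exponential in $1/(\eps-\eps_c)$. The pathwise estimates, the order of the transition and its critical behavior are Open Problems 9--11 in Velenik's survey~\cite{V06}. The question of the order is also raised in~\cite{Bo,GL}.

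\subsection{Results}
We address these questions for every $V$ as above. Let $\bar a$ be the effective stiffness of the field, defined in Proposition~\ref{p:hom}, and let $g=1/(2\pi\bar a)$. The first result gives the singularity at the transition.

\begin{theorem}\label{t:1}
We have $0<\eps_c<\infty$, and there is $\kappa=\kappa(V)\in(0,\infty)$ such that
\[
\lim_{\tau\downarrow0}\tau\log f(\eps_c+\tau)=\lim_{\tau\downarrow0}\tau\log\rho(\eps_c+\tau)=-\kappa .
\]
\end{theorem}

The same constant governs the height, in finite and in infinite volume.

\begin{theorem}\label{t:2}
As $\tau\downarrow0$ and $N\to\infty$ in any manner, with $N=\infty$ allowed,
\[
m_N(\eps_c+\tau)=(\sqrt g+o(1))\min\{2\log N,\ \kappa/\tau\}.
\]
\end{theorem}

The last result covers the whole wet phase, including the critical point. We write $\preceq$ for stochastic domination and $\mu+y$ for the law of $h+y$ under $\mu$.

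\begin{theorem}\label{t:3}
There is $C<\infty$ such that for all $\eps\le\eps_c$, $N\ge3$ and $\Lambda\subset\Lambda_N$,
\[
\mu^0_\Lambda-w\ \preceq\ \mu^\eps_\Lambda\ \preceq\ \mu^0_\Lambda,\qquad
w=C\log\Big(2+\min\Big\{\frac1{\eps_c-\eps},\ \log N\Big\}\Big).
\]
Moreover, $|m_N(\eps)-2\sqrt g\log N|\le C(\log\log N)^4$ and $\mu^\eps_{\Lambda_N}(h_0=0)\le N^{-2}(\log N)^C$.
\end{theorem}

\subsubsection{Remarks on the theorems}
\begin{enumerate}
\item The transition is continuous and of infinite order. The constants $\eps_c$, $\kappa$ and $g$ depend on $V$, but the form of the singularity does not.
\item No Gibbs measure exists for $\eps\le\eps_c$. Such a measure would dominate every $\mu^{\eps_c}_{\Lambda_N}$, and under these the neighbors of the origin are not tight, since the contact probability tends to zero.
\item We treat $\delta$-pinning only, and have not optimized the power of $\log\log N$.
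\end{enumerate}

\subsection{Proof overview}
Rescale the field so that $\bar a=1$, and put $\alpha=\sqrt{8\pi}$. Let $B_n$ be the disc of radius about $e^{2\pi n}$ defined in Subsection~\ref{s:geo}, and set
\begin{equation}\label{e:defs}
\nu^\eps_n=\mu^\eps_{B_n\setminus\{0\}},\qquad F_x=\sum_{y\sim x}V'(h_y),\qquad S_n(\eps)=\nu_n^\eps(F_0),\qquad d_n(\eps)=1-\eps S_n(\eps).
\end{equation}

\subsubsection{Reduction to the hard wall}
Under $\mu^\eps_{B_n}$, the mean upward force of the wall at the origin is the contact probability times $d_n/\eps$. Together with FKG, this shows that raising $\eps$ by $\dd\eps$ lowers the field by at most $\dd\eps/d_{n+1}$. Conversely, raising $\eps$ by a large multiple of $d_n$ produces a free energy of roughly $|B_n|^{-1}$ or more. The theorems therefore follow from an expansion
\begin{equation}\label{e:goal}
d_n(\eps_c+\tau)=\alpha(\varkappa/n-\tau)+o(1/n),
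\end{equation}
valid until the right side is nearly zero.

\subsubsection{Reduction to a Brownian excursion}
Under $\nu^0_n$, the average of the field near $\partial B_t$, minus $\alpha t$, is close to a Brownian excursion of length $n$. For the DGFF, a description of this kind underlies the cluster law of Biskup and Louidor~\cite{BL}. It plays the role of the random walk along a branch in~\cite{FHL1}. For general $V$ there is no decomposition into independent scales. We use an approximate Gaussian integration by parts, obtained by homogenization, and a monotone coupling. The error of the approximation is far larger than the term $1/n$ in~\eqref{e:goal}. It is, however, a \emph{relative}~error for all increasing observables, which allows us to iterate over scales.

\subsubsection{Reaching the critical point}
To use the excursion at $\eps_c$, we need a rough lower bound on $d_n(\eps_c)$. We get it from the case $\eps=0$, through an exact differential equation for the probability that a contact is isolated.

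\subsubsection*{Paper outline}
Section~\ref{s:2} collects standard tools. Section~\ref{s:3} contains the homogenization estimates and Section~\ref{s:4} the extreme value estimates. The excursion is derived in Section~\ref{s:5}. Pinning enters in Section~\ref{s:6}, and the theorems are proved in Section~\ref{s:7}.

\section{General preliminaries}\label{s:2}
Constants $C,c$ depend only on $V$ and on parameters declared fixed. Levels such as $k,l,n,s,t$ are integers, large when needed, and we omit rounding. Throughout, $\omega=\log^2n$. We write $\partial_xH=\sum_{y\sim x}V'(h_x-h_y)$. Thus $\langle\nabla v,V'(\nabla h)\rangle=\sum_xv_x\partial_xH$ for finitely supported $v$, where the inner product is over edges.

\subsection{FKG property of measures}
Since $V$ is convex, $e^{-H}$ times any product measure satisfies the FKG lattice condition. We use the FKG and Holley inequalities~\cite{Pr} freely. They show that the field increases with the boundary condition and when a wall is added. They also show that $\mu^\eps_\Lambda$ increases with $\Lambda$ and decreases with $\eps$, even if $\eps$ depends on the site. Note that $\mu^\eps_\Lambda(\,\cdot\mid h_x=0)=\mu^\eps_{\Lambda\setminus\{x\}}$.

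\subsection{Log-concavity}
A \emph{convex measure} is obtained from some $\rP_\Lambda^b$ by a tilt $e^{\lambda h_z}$, $|\lambda|\le\alpha$, and by conditioning on $h\ge0$ on a set $W\subset\Lambda$, its \emph{wall}. It is \emph{free} if $\lambda=0$ and $W=\emptyset$. Let $\pi_x$ be the density of $h_x$ at $0+$ if $x\in W$, and zero otherwise, and let $\pi(R)=\sum_{x\in R}\pi_x$. Integration by parts gives $\rE\,\partial_xH=\pi_x+\lambda1_{\{x=z\}}$ for $x\in\Lambda$. We need four facts about convex measures.

\emph{Concentration}~\cite{BoL}. If $G$ is $\sigma$-Lipschitz for the norm $\|\nabla\cdot\|_2$, then $\rE e^{y(G-\rE G)}\le e^{Cy^2\sigma^2}$ for all $y$. In particular, a linear functional is sub-Gaussian, with \emph{variance proxy} at most $C$ times its DGFF variance.

\emph{Shifts.} If $v$ vanishes on $W$ and off $\Lambda$, then for every event $E$,
\begin{equation}\label{e:shift}
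\rP(E+v)\ge\rP(E)^2e^{-c_+\|\nabla v\|_2^2}.
\end{equation}
This follows from $H(h+v)+H(h-v)\le2H(h)+c_+\|\nabla v\|_2^2$ and Cauchy--Schwarz.

\emph{The minimum.} For $R\subset W$, let $p(y)$ be the probability that $\min_Rh\ge y$ once the wall is removed from $R$. By Pr\'ekopa's theorem $p$ is log-concave, and $-p'(0)/p(0)=\pi(R)$. Hence
\begin{equation}\label{e:min}
y^{-1}\log\big(p(-y)/p(0)\big)\le\pi(R)\le-\log p(1),\qquad y>0 .
\end{equation}

\emph{Covariances.} If $W=\emptyset$, then $\Cov(h_x,h_y)\ge0$ is the Green function of a uniformly elliptic random walk with time-dependent conductances, killed outside $\Lambda$; see~\cite{GOS,DD}. By Nash's heat kernel bound its mean exit time is $O(|\Lambda|)$, so
\begin{equation}\label{e:HS}
\textstyle\sum_y\Cov(h_x,h_y)\le C|\Lambda| .
\end{equation}

A convex measure has \emph{size $n$} if $\operatorname{diam}\Lambda\le e^{Cn}$ and $|b|\le Cn^3$. Then $h_x$ has variance proxy $O(n)$. By monotonicity and symmetry, free means lie between $\min b$ and $\max b$, and the tilt moves them by $O(n)$. Once $b$ is raised by $O(n^3)$, the wall constraint has probability at least $1/2$. So $\max|h|=O(n^3)$ outside an event of probability $e^{-n^2}$, with Gaussian tails beyond. Off this event, conditioning on the field outside a subdomain gives again a measure of size $n$. We ignore the event without further mention.

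Taking $y=Cn^3$ in~\eqref{e:min} gives, for measures of size $n$,
\begin{equation}\label{e:min2}
-\log p(0)\le Cn^3\pi(R)+Ce^{-n^2}.
\end{equation}
Suppose that some $v$ with $\|\nabla v\|_2\le C$ equals $1$ on $R$ and $0$ off $\Lambda$. Then FKG and~\eqref{e:shift}, applied without any wall to $Cn^3v$, give $p(1)\ge e^{-n^C}$. In this case
\begin{equation}\label{e:crude}
\pi(R)\le n^C .
\end{equation}

\subsection{Langevin dynamics}
The measure $\rP^b_\Lambda$ is reversible for $\dd h=\nabla\cdot V'(\nabla h)\,\dd\mathsf t+\sqrt2\,\dd\mathsf B$. As in Funaki and Spohn~\cite{FS}, the difference $u$ of two solutions driven by the same noise solves $\partial_{\mathsf t}u=\nabla\cdot a\nabla u$. Here $a\in[c_-,c_+]$ is the average of $V''$ between the two gradients. If $|u|\le K$ in a cylinder of radius $L$ and duration $L^2$, then in any interior cylinder of comparable size,
\begin{equation}\label{e:DGN}
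|u(x)-u(y)|\le CK(|x-y|/L)^\gamma,\qquad L^{-2}\textstyle\int\|\nabla u\|_2^2\,\dd\mathsf t\le CK^2 .
\end{equation}
These are the De Giorgi--Nash--Moser and Caccioppoli inequalities; see~\cite{DD,GOS}. We take $\gamma\in(0,1)$ small enough to be also a H\"older exponent of $V''$. In the stationary dynamics the drift is centered and sub-Gaussian, so bounds on $\max|h|$ extend to time intervals by a union bound. This yields the following.

\begin{lemma}\label{l:couple}
Let $\rP^b_\Lambda$ have size $n$. We can couple $h\sim\rP^b_\Lambda$ and $\psi\sim\rP^0_\Lambda$ so that, outside an event of probability $e^{-n^2}$,
\[
|(h-\psi)_x-(h-\psi)_y|\le Cn^3(|x-y|/L)^\gamma
\]
whenever $x,y$ are at distance at least $L$ from $\Lambda^c$. The same bound holds for $|\rE h_x-\rE h_y|$.
\end{lemma}

\subsection{Concentric averages}\label{s:geo}
Let $\Delta v(x)=\sum_{y\sim x}(v_y-v_x)$. The potential kernel $\fa$ satisfies $\fa(0)=0$ and $\Delta\fa=1_{\{0\}}$. Moreover $\fa(x)=\frac1{2\pi}\log|x|+\text{const}+O(|x|^{-2})$, and $|\nabla^j\fa|\le C|x|^{-j}$ for $1\le j\le3$; see~\cite{LL}. Put
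\[
B_t=\{x:\fa(x)<t\},\qquad R(s,t)=B_t\setminus B_s .
\]
Then $|B_t|\asymp e^{4\pi t}=e^{\alpha^2t/2}$ and $B_t+B_t\subset B_{t+1}$. Fix a smooth convex $\Theta$ with $\Theta(y)=y^+$ for $|y|\ge1/4$. Then $\sigma_t=\Delta[\Theta(\fa-t)]$ is a probability measure on $\{|\fa-t|<1/2\}$, bounded by $Ce^{-4\pi t}$. Define
\[
Y_{x,t}=\sum_y\sigma_t(y)h_{x+y},\qquad Y_t=Y_{0,t},\qquad X_t=Y_t-\alpha t .
\]
For $k<l$ let $\chi_{k,l}=\Theta(\fa-k)-\Theta(\fa-l)$, so that $Y_l-Y_k=\langle\nabla\chi_{k,l},\nabla h\rangle$. The corresponding flux is
\[
\Xi_{k,l}=\langle\nabla\chi_{k,l},V'(\nabla h)\rangle=-\sum_y\big(l-k-\chi_{k,l}(y)\big)\,\partial_yH .
\]

\section{Homogenization}\label{s:3}

\subsection{Flux and gradient}
Homogenization of gradient fields goes back to Naddaf and Spencer~\cite{NS}. Quantitative results related to the next one are due to Miller~\cite{Mi}, Armstrong and Wu~\cite{AW}, and Armstrong and Dario~\cite{AD}. We prove the form that we need. The use of a tilted periodic dynamics as a corrector is taken from~\cite{AD}.

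\begin{proposition}\label{p:hom}
There is $\bar a\in[c_-,c_+]$ with the following property. Let $K\ge1$ and $|b|\le K$. Let $\eta$ be supported in $\Lambda_L$, with $|\nabla^j\eta|\le L^{-j}$ for $j=0,1,2$. Then for $i=1,2$,
\begin{equation}\label{e:hom}
\Big|\sum_x\eta(x)\,\rE^b_{\Lambda_{2L}}\big[V'(\nabla_ih(x))-\bar a\nabla_ih(x)\big]\Big|\le CK^2L^{1-c}.
\end{equation}
\end{proposition}

\begin{proof}
Take $i=1$. On the torus of side $8L$, let $\mathrm T_\xi$ be the law on mean-zero functions with energy $\sum V(\nabla\psi+\xi e_1)$. Here $e_1$ equals $1$ on horizontal edges and $0$ on vertical ones. By symmetry, $\rE\psi_x=0$ and $\rE V'(\nabla\psi+\xi e_1)$ is a multiple of $e_1$. Fix $\xi=L^{\gamma/2-1}$ and call this multiple $\xi a_L$. The free energy per site is even in the tilt. Its second derivative is at most $c_+$, and at least $c_-$ by Pr\'ekopa's theorem. Thus $a_L\in[c_-,c_+]$.

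On the time interval $[0,3L^2]$, run stationary dynamics $h$ for $\rP^b_{\Lambda_{2L}}$ and $\psi$ for $\mathrm T_0$. They are driven by $\mathsf B$ and by $\mathsf B-\bar{\mathsf B}$, where $\bar{\mathsf B}$ is the spatial average. The time reversal of $\psi$ solves the same equation with another noise. Use that noise to drive a stationary dynamics for $\mathrm T_\xi$, and reverse time again to get $\psi^\xi$. Put
\[
u=h-\psi-\sqrt2\,\bar{\mathsf B},\qquad v=\xi x_1+\psi^\xi-\psi .
\]
In $\Lambda_{2L}$ we have $\partial_{\mathsf t}u=\nabla\cdot J_u$ and $-\partial_{\mathsf t}v=\nabla\cdot J_v$, where
\[
J_u=V'(\nabla h)-V'(\nabla\psi)=a^u\nabla u,\qquad J_v=V'(\nabla\psi^\xi+\xi e_1)-V'(\nabla\psi)=a^v\nabla v .
\]
Write $\lesssim$ for a bound up to a random factor whose moments are all $L^{o(1)}$. By concentration, $\sup|u|\lesssim K$ and $\sup|v-\xi x_1|\lesssim1$. On $\Lambda_{3L/2}\times[L^2,2L^2]$, with norms averaged in time, \eqref{e:DGN} gives
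\[
\|\nabla u\|_2\lesssim K,\qquad\|\nabla v\|_2\lesssim\xi L,\qquad|a^u-a^v|\le C(|\nabla u|+|\nabla v|)^\gamma\lesssim KL^{-\gamma^2/2}.
\]
Identify a function on sites with its average over the two ends of an edge. Summation by parts gives
\begin{equation}\label{e:divcurl}
\frac{\dd}{\dd\mathsf t}\sum\eta uv=-\sum v\,\nabla\eta\,J_u+\sum u\,\nabla\eta\,J_v-\sum\eta\,(a^u-a^v)\nabla u\nabla v .
\end{equation}
Average this against a smooth probability density on $[L^2,2L^2]$ and take expectations. The last term is $\lesssim K^2\xi L^{1-\gamma^2/2}$. On the left and in the first term on the right, replacing $v$ by $\xi x_1$ costs $\lesssim K$. The left side then vanishes, because $\rE u=\rE h$ is constant in time. The first term becomes $\xi\sum\eta\,\rE V'(\nabla_1h)$, because $\rE J_u=\rE V'(\nabla h)$ is divergence-free.

For the middle term, cut the support of $\eta$ into boxes of side $\ell=L^{1-\gamma/4}$. On each box, $|u\nabla\eta|\lesssim K/L$, and $u\nabla\eta$ oscillates by $\lesssim KL^{-1}(\ell/L)^\gamma$. The sum over a box of either component of $J_v-\xi a_Le_1$ is centered, with standard deviation $O(\ell)$ by concentration. So replacing $J_v$ by $\xi a_Le_1$ costs $\lesssim K\xi L(\ell/L)^\gamma+KL/\ell$. The term becomes $-\xi a_L\sum\eta\,\rE\nabla_1h$.

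Divide by $\xi$. Replacing the edge averages of $\eta$ by its values at sites costs a further $\lesssim K$. We obtain~\eqref{e:hom} with $a_L$ in place of $\bar a$.

Finally, let $L\le L'\le2L$, and let $h=\psi+x_1/L$ with $\psi\sim\mathrm T_{1/L}$ on the torus of side $16L$. Apply the estimate conditionally at both scales, with one $\eta\ge0$ of total mass $cL^2$. Here $K\lesssim1$ and $\rE\nabla_1h=1/L$, so $|a_L-a_{L'}|\le CL^{-c}$. Hence $a_L=\bar a+O(L^{-c})$ for some $\bar a$. Since $|\sum\eta\,\rE\nabla_1h|\le CKL$, the claim follows.
\end{proof}

Multiplying $h$ and $\eps$ by $\sqrt{\bar a}$, \emph{we assume from now on that $\bar a=1$.} The theorems are invariant under this rescaling.

\begin{lemma}\label{l:IBP}
For a convex measure of size $n$ whose domain contains $R(k-1,l+1)$,
\[
\big|\rE\big[(\Xi_{k,l}-Y_l+Y_k)\,G\big]\big|\le n^Ce^{-ck}
\]
holds with $G=1$. If the measure is free, it holds for every function $G$ of $(Y_i)_i$ with $|G|\le1$ and $|\partial_iG|\le1$.
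\end{lemma}

\begin{proof}
We may take $l=k+1$. Let $r=e^{2\pi k}$ and $L=r^{1-\delta}$, with $\delta$ a small constant. A smooth partition of unity writes $\Xi_{k,l}-Y_l+Y_k$ as a sum of $O(r^2/L^2)$ terms $Z_Q$. They are indexed by translates $Q$ of $\Lambda_{2L}$ with bounded overlap, and each consists of two sums as in~\eqref{e:hom} multiplied by $C/r$. Under the free measure in $Q$, given the field outside, $Z_Q$ has mean $O(n^6L^{1-c}/r)$ and variance proxy $O(L^2/r^2)$. The conditional variance of $G$ is $O(L^4/r^4)$. So in the free case the total is at most
\[
C(r/L)^2\big(n^6L^{1-c}/r+(L/r)^3\big)\le n^Ce^{-ck}.
\]
Now let $G=1$. A tilt affects $O(1)$ boxes, and moves the conditional mean of each $Z_Q$ by $O(\sqrt n\,L/r)$. Conditioning a variable of variance proxy $1$ on an event of probability $p$ moves its mean by at most $Cn\log(1/p)+e^{-n^2}$. By~\eqref{e:min2}, the wall therefore contributes at most $n^C(L/r)\sum_Q(\pi(Q)+e^{-n^2})$. We conclude by~\eqref{e:crude}.
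\end{proof}

In particular, if $x+B_{l+1}\subset\Lambda$ and $\omega\le k<l$, a convex measure of size $n$ satisfies
\begin{equation}\label{e:mean}
\rE(Y_{x,k}-Y_{x,l})=\sum_y\big(l-k-\chi_{k,l}(y-x)\big)\big(\pi_y+\lambda1_{\{y=z\}}\big)+O(1).
\end{equation}
The weight of $y$ is non-negative, vanishes off $x+B_{l+1}$, and equals $(l-\max\{k,\fa(y-x)\})^++O(1)$.

\subsection{The radial process}
\begin{lemma}\label{l:bridge}
Consider a free measure of size $n$ whose domain contains $R(k-1,l+1)$, and let $\omega\le u\le k$. The field can be coupled with a standard Brownian bridge $\mathsf W$ on $[k,l]$, from $0$ to $0$, so that with probability at least $1-e^{-cu}$,
\[
\Big|X_i-\tfrac{l-i}{l-k}X_k-\tfrac{i-k}{l-k}X_l-\mathsf W_t\Big|\le u\qquad\text{for all integer $i$ and real $t$ in $[k,l]$ with }|t-i|\le1 .
\]
\end{lemma}

\begin{proof}
The first three terms add up to $Z_i=\langle\nabla v_i,\nabla h\rangle$, where $v_i=\chi_{k,i}-\frac{i-k}{l-k}\chi_{k,l}$ is supported in the domain. Put $\Sigma_{ij}=\langle\nabla v_i,\nabla v_j\rangle$. Integration by parts and Lemma~\ref{l:IBP} give
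\[
\Big|\rE[Z_iG(Z)]-\sum_j\Sigma_{ij}\rE\,\partial_jG(Z)\Big|\le n^Ce^{-ck}\|G\|_{C^1}.
\]
Let $Z'$ be an independent centered Gaussian vector with covariance $\Sigma$. Differentiating $\rE\varphi(\sqrt yZ+\sqrt{1-y}\,Z')$ in $y$ gives $|\rE\varphi(Z)-\rE\varphi(Z')|\le n^Ce^{-ck}\|\varphi\|_{C^2}$.

Regard $v_i$ as a function of $t=\fa$. Then $\Sigma_{ij}=\int v_i'v_j'\,\dd t+O(e^{-ck})$, so we may instead take $Z_i'=\int v_i'\,\dd\mathsf W$. Choose mollified indicators for $\varphi$. By Strassen's theorem there is a coupling with $\max_i|Z_i-Z_i'|\le1$ outside an event of probability $n^Ce^{-ck}$. Finally, $Z_i'-\mathsf W_i$ is Gaussian with bounded variance, and the oscillation of $\mathsf W$ on a unit interval is sub-Gaussian.
\end{proof}

\section{Extreme value estimates}\label{s:4}
The maximum of the free gradient field is studied in~\cite{BW,SWZ}. We need estimates with general boundary conditions, and derive them from Section~\ref{s:3} by tilting at one site.

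\subsection{The field under a point force}
\begin{lemma}\label{l:point}
{\rm(a)} Consider a convex measure of size $n$, tilted at the origin, with $B_{j+\omega}\subset\Lambda\setminus W$ and $j\ge\omega$. Then $|\rE h_x-\rE h_0|\le Cj$ on $B_j$.

{\rm(b)} Consider a free measure of size $n$ with $B_{t+1}\subset\Lambda\subset B_{t+4}$ and $t\ge3\omega$. Then $\rE h_0=\rE Y_t+O(\omega)$ and
\[
\log\rE e^{-\alpha h_0}=-\alpha\rE h_0+\alpha^2t/2+O(\omega).
\]
\end{lemma}

\begin{proof}
(a) Condition on the field off $B_{j+\omega}$. Without the tilt, the conditional means at $0$ and $x$ differ by at most $1$, by Lemma~\ref{l:couple}. The tilt moves each by $O(j)$, because conditional variances are $O(j)$.

(b) Let $\rE_\lambda$ refer to the tilt $e^{\lambda h_0}$. By (a), \eqref{e:mean} and~\eqref{e:HS} in turn,
\[
\rE_\lambda h_0=\rE_\lambda Y_\omega+O(\omega)=\rE_\lambda Y_t+\lambda t+O(\omega)=\rE Y_t+\lambda t+O(\omega).
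\]
Take $\lambda=0$ for the first claim, and integrate over $\lambda\in[-\alpha,0]$ for the second.
\end{proof}

\begin{lemma}\label{l:pulled}
Let $n/2\le T\le n$ and $4\omega\le w\le\sqrt n$. Let $\sP$ be a convex measure of size $n$ with tilt $e^{-\alpha h_0}$, with $B_{T+3}\subset\Lambda\setminus W$ and $\Lambda\subset B_{T+2\omega}$. Suppose that $|\sE Y_{x,T+1}-\alpha T|\le w$ for all $x\in B_T$. Then
\begin{equation}\label{e:profile}
\sE Y_{x,k}=\alpha\max\{k,\fa(x)\}+O(w),\qquad x\in B_T,\quad\omega\le k\le T .
\end{equation}
For $w\le u\le\sqrt n$, the following event $\mathcal G_u$ has probability at least $1-e^{-u}$:
\begin{gather*}
|h_x-h_0|\le Cu\ \text{ on }B_{u+1},\qquad h_x\ge X_{\lfloor\fa(x)\rfloor}-Cu\ \text{ on }R(u,T),\\
|X_{i+1}-X_i|\le Cu\ \text{ for }u\le i<T,\qquad|X_T|\le Cu .
\end{gather*}
Moreover,
\begin{equation}\label{e:ballot}
\sP\big(h\ge-Cw\text{ on }B_T,\ h_0\le Cw\big)\ge n^{-C}.
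\end{equation}
\end{lemma}

\begin{proof}
Equation~\eqref{e:profile} follows from~\eqref{e:mean}. The first, third and fourth conditions of $\mathcal G_u$ follow from Lemma~\ref{l:point}(a), \eqref{e:profile} and concentration.

For the second, fix $t\in[u,T)$ and cover $R(t,t+1)$ by $e^{C\omega}$ discs $z+B_{t-\omega}$ centered in it. Condition on the field off $z+B_{t-1}$, where the measure is free. By Lemmas~\ref{l:couple} and~\ref{l:point}(b), the conditional means on $z+B_{t-\omega}$ are within $O(\omega)$ of the conditional mean of $Y_{z,t-3}$. The latter average has bounded conditional variance proxy. Chernoff's bound, summed over at most $Ce^{\alpha^2t/2}$ sites, gives
\[
\sP\Big(\min_{z+B_{t-\omega}}h\le Y_{z,t-3}-\alpha t-y\Big)\le e^{C\omega-y}.
\]
Also, $Y_{z,t-3}-Y_t$ has mean $O(w)$ and bounded variance proxy. Take $y=Cu$ and sum over $z$ and $t$.

For~\eqref{e:ballot}, note that $\sE h_0=O(w)$. The law of $h_0$ is log-concave with variance $O(n)$, so $|h_0-\sE h_0|\le1$ has probability at least $cn^{-1/2}$. Condition on the field off $R(w+1,T-1)$ and apply Lemma~\ref{l:bridge}. With conditional probability at least $c/n$, the process $X$ stays above its chord over $[w+2,T-2]$ minus $Cw$. Intersect these two events with $\mathcal G_w$.
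\end{proof}

\subsection{The repulsion height}
\begin{lemma}\label{l:low}
Let $3n/4\le t\le n$, and let $\rP$ be a free measure of size $n$ on $B_t$ with $\rE h_0\le\alpha t$. Then $\rP(\min_{B_t}h<0)\ge e^{-C\omega^2}$.
\end{lemma}

\begin{proof}
Raising $b$ by a constant, we may assume that $\rE h_0=\alpha t$. Let $T=t-\omega$. By Lemma~\ref{l:couple}, the mean is $\alpha t+O(1)$ on $B_{T+3}$. For $x\in B_{T-1}$, let $\sP$ be $\rP$ tilted by $e^{-\alpha h_x}$. For $y\in x+B_T$, the tilt moves $\rE Y_{y,t-2}$ by $O(1)$ by~\eqref{e:HS}, and hence $\rE Y_{y,T+1}$ by $O(\omega)$ by~\eqref{e:mean}. So Lemma~\ref{l:pulled} applies around $x$ with $w=C\omega$.

Shift the event in~\eqref{e:ballot} up by $Cw$ on $(x+B_T)\setminus\{x\}$ and down by $2Cw$ at $x$. This can be done with $\|\nabla v\|_2=O(\omega)$. By~\eqref{e:shift}, the event
\[
E_x=\{-C\omega\le h_x<0,\ h\ge0\text{ on }B_{T-1}\setminus\{x\}\}
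\]
has $\sP(E_x)\ge e^{-C\omega^2}$. Lemma~\ref{l:point}(b) then gives $\rP(E_x)\ge e^{-\alpha^2t/2-C\omega^2}$. The events $E_x$ are disjoint, and there are at least $e^{\alpha^2t/2-C\omega}$ of them.
\end{proof}

\begin{proposition}\label{p:height}
Under $\mu^0_{B_n}$ we have $\pi_0\le n^Ce^{-4\pi n}$ and
\[
\alpha n-C\log^4n\le\mu^0_{B_n}(h_0),\qquad\max_x\mu^0_{B_n}(h_x)\le\alpha n+C\log^2n .
\]
\end{proposition}

\begin{proof}
By monotonicity in the domain, $\pi_0$ is at most the value of $\pi_x$ under $\mu^0_{B_{n-1}}$, for each $x\in B_{n-2}$. Sum over $x$ and use~\eqref{e:crude}.

By Lemma~\ref{l:point}(b) and a union bound, the free field on $B_{n+3}$ with $b\equiv\alpha n+C\omega$ is positive on $B_{n+1}$ with probability at least $1-e^{-\omega}$. Conditioned on this event, it dominates $\mu^0_{B_n}$ on $B_n$. This gives the upper bound.

For the lower bound, let $t=n-C'\omega^2$ and condition on the field off $B_t$. Suppose that the free measure with the resulting boundary condition has mean at most $\alpha t$ at the origin. Then Lemma~\ref{l:low} and~\eqref{e:min2} show that the conditional value of $\pi(B_t)$ is at least $e^{-C\omega^2}$. The mean of this conditional value is at most $n^Ce^{-4\pi C'\omega^2}$, by the first claim. For large $C'$, the free mean therefore exceeds $\alpha t$ with probability at least $1-e^{-\omega}$. The wall only raises it.
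\end{proof}

Consider a convex measure without tilt, which has a wall on $R(i-2,i+2)$ and is non-negative on the boundary of this annulus. Comparison with $\mu^0_{R(i-2,i+2)}$, under which $X_i$ has bounded variance proxy, gives
\begin{equation}\label{e:barrier}
\rE X_i\ge-C\log^4i,\qquad\rP(X_i\le-C\log^4i-y)\le e^{-cy^2}\quad(y>0).
\end{equation}

\section{Reduction to a Brownian excursion}\label{s:5}
Let $\psi\sim\rP^0_{R(s-3,s+3)}$, and let $\mathcal R$ be the norm of an independent standard Gaussian vector in $\mathbb R^3$. For a non-decreasing $[0,1]$-valued function $G$ of the field on $R(s-1,s+1)$, put
\[
\varphi(y)=\rE\,G(\psi+\alpha s+y),\qquad\Psi(v)=\rE\,\varphi(\sqrt{sv}\,\mathcal R),\qquad v\in[\tfrac12,1].
\]
We call a quantity \emph{negligible} if it is $O(e^{-c\log^2s})$. Two facts follow from the explicit density of $\mathcal R$, after discarding $\{\mathcal R>\log s\}$. Up to negligible terms, for $j=1,2$ and $y=O(s^{1/6})$,
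\begin{equation}\label{e:Psi}
|\Psi^{(j)}(v)|\le C\Psi(v)\log^4s,\qquad\rE\,\varphi(\sqrt{sv}\,\mathcal R+y)=(1+O(s^{-1/4}))\Psi(v).
\end{equation}

\begin{proposition}\label{p:core}
Uniformly in such $G$, in $2s\le n\le s^2$ and in $|y|\le s^{1/6}$,
\[
\nu^0_n\big(G(h+y)\big)=\big(1+O(s^{-1/12})\big)\Psi(1-s/n)+O(e^{-c\log^2s}).
\]
Moreover, $\nu^0_n\big(h\ge n^{1/4}\text{ on }R(n/8,7n/8)\big)\to1$ as $n\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: a reference measure with no wall in the bulk.} For $i=1,2$, let $\sP_i$ be the convex measure on $B_n$ with $b=0$, tilt $e^{-\alpha h_0}$ and wall $R(n-5i,n)$. Let $T_i=n-5i-3$ and $x\in B_{T_i}$. Since $\sP_i\preceq\mu^0_{B_n}$, we have $\sE_iY_{x,T_i+1}\le\alpha n+C\omega$. Each site in the support of $Y_{x,n-2}$ is the center of a translate of $B_{n-4}$ which lies, with its boundary, in the wall. So~\eqref{e:mean} and Proposition~\ref{p:height} give
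\[
\sE_iY_{x,T_i+1}\ge\sE_iY_{x,n-2}-C\ge\alpha n-C\omega^2 .
\]
Thus Lemma~\ref{l:pulled} applies to both measures with $w=C\omega^2$.

By~\eqref{e:ballot} and~\eqref{e:shift}, there is $w'=O(w)$ with $\sP_1(h\ge0\text{ on }B_{n-10},\ h_0\le w')\ge e^{-Cw^2}$ and $\sP_2(h_0\le w')\ge n^{-C}$. Given $h_0\le w'$, the measure $\sP_2$ dominates $\sP_1$. Hence
\[
\mathcal E=\{h\ge0\text{ on }B_n,\ h_0\le w'\}\qquad\text{satisfies}\qquad\sP_2(\mathcal E)\ge e^{-Cw^2}.
\]
Write $\sP=\sP_2$, $T=T_2$ and $\sP^+=\sP(\,\cdot\mid\mathcal E)$. Conditioning on $h_0$ shows that $\nu^0_n\preceq\sP^+\preceq\nu_n^0+w'$. So it suffices to treat $\sP^+$, with $|y|\le2s^{1/6}$.

Put $u=s^{1/12}$ and $M=s^{1/6}$. Call an event \emph{rare} if its probability is at most $e^{-cu}$. An event which is rare under $\sP$ is rare under $\sP^+$. By Markov's inequality, it is also conditionally rare given any $\sigma$-field, outside a rare set of conditions. This applies to $\mathcal G_u^c$. By~\eqref{e:barrier}, $\{\min_{u\le i\le T}X_i<-u\}$ is rare under $\sP^+$.

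\emph{Step 2: only the radial average matters.} Let $b$ be the field off $D=R(s-3,s+3)$. Given $b$, the field has law $\rP^b_D$ under $\sP$, and law $\rP^b_D(\,\cdot\mid h\ge0\text{ on }D)$ under $\sP^+$. Under $\sP$, couple it with $\psi$ as in Lemma~\ref{l:couple}.

Cover $R(s-1,s+1)$ by $e^{C\omega}$ discs $z+B_{s-\omega}$. On each, $h-\psi$ is within $1$ of its average $Y_{z,s-\omega}(h)-Y_{z,s-\omega}(\psi)$. By~\eqref{e:profile}, $Y_{z,s-\omega}(h)-Y_{s+4}(h)$ has mean $O(w)$, while $Y_{z,s-\omega}(\psi)$ is centered. Both have variance proxy $O(\omega)$. Using also $\mathcal G_u$, we get that outside a rare event
\[
h=\psi+\alpha s+X_{s+4}+O(u)\ \text{ on }R(s-1,s+1),\qquad h\ge X_{s+4}-Cu\ \text{ on }D .
\]
Note that $X_{s+4}$ is determined by $b$, and that $X_{s+4}\ge-u$ outside a $\sP^+$-rare set of $b$. So outside such a set, the wall on $D$ is violated only on a rare event under $\rP_D^{b+C'u}=\rP^b_D+C'u$. Since
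\[
\rP^b_D\preceq\rP^b_D(\,\cdot\mid h\ge0\text{ on }D)\preceq\rP_D^{b+C'u}(\,\cdot\mid h\ge0\text{ on }D),
\]
we conclude that, up to negligible terms,
\begin{equation}\label{e:radial}
\sE^+\varphi(X_{s+4}-CM)\le\sE^+G(h+y)\le\sE^+\varphi(X_{s+4}+CM).
\end{equation}

\emph{Step 3: the radial process.} Let $k$ and $l$ be the first and last $i\in[u,T]$ with $X_i\ge M$. A Brownian bridge of length $\sqrt s$ stays in $[-2M,2M]$ with probability at most $Ce^{-cs^{1/6}}$. By Lemma~\ref{l:bridge}, it is therefore rare that $X$ stays in $[-u,M]$ on $[u,u+\sqrt s]$ or on $[T-\sqrt s,T]$. On $\mathcal G_u\cap\mathcal E$, both $X_u$ and $X_T$ are $O(u)$. So outside a $\sP^+$-rare event,
\[
k\le2\sqrt s,\qquad l\ge n-2\sqrt s,\qquad X_k=M+O(u),\qquad X_l=M+O(u).
\]

Condition on $k$, $l$ and the field $b$ off $R=R(k+1,l-1)$. For fixed $i<j$, the event $\{k=i,\,l=j\}$ depends only on the field off $R(i+1,j-1)$. So the conditional laws under $\sP$ and $\sP^+$ are $\rP^b_R$ and $\rP^b_R(\,\cdot\mid h\ge0\text{ on }R)$. Discard a rare set of conditions. Under $\rP_R^b$, Lemma~\ref{l:bridge} and $\mathcal G_u$ give $X=M+\mathsf W+O(u)$ outside a rare event, with $\mathsf W$ a Brownian bridge on $[k+2,l-2]$. Up to rare events,
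\[
\{M+\min\mathsf W\ge Cu\}\subset\{h\ge0\text{ on }R\}\subset\{M+\min\mathsf W\ge-Cu\}.
\]
The first inclusion comes from $\mathcal G_u$ and the second from~\eqref{e:barrier}. By the reflection principle, both outer events have probability $(1+O(u/M))\,2M^2/n$. This is only polynomially small, so rare events remain rare after the conditioning.

Conditioned on either outer event, $\mathsf W$ is a translate of a three-dimensional Bessel bridge with endpoints $O(M)$. It can thus be coupled within $O(M)$ of a Brownian excursion on $[k+2,l-2]$. At time $s+4$, this excursion has the law of $(\sqrt{s(1-s/n)}+O(1))\mathcal R$. Since $u/M=s^{-1/12}$, the first claim follows from~\eqref{e:radial} and~\eqref{e:Psi}.

For the second claim take $s=\lfloor n/2\rfloor$. The excursion exceeds $n^{1/3}$ on $[n/9,8n/9]$ with probability tending to one, and we conclude by $\mathcal G_u$.
\end{proof}

\section{The force exerted by the wall}\label{s:6}

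\subsection{Comparison with the hard wall}
Let $\mu=\mu^\eps_\Lambda$, $\mu^x=\mu^\eps_{\Lambda\setminus\{x\}}$ and $q_x=Z^\eps_{\Lambda\setminus\{x\}}/Z^\eps_\Lambda$. Then $\mu(x\in A)=\eps q_x$, and
\begin{equation}\label{e:deps}
\partial_\eps\,\mu(G)=-\sum_{x\in\Lambda}q_x\big(\mu(G)-\mu^x(G)\big).
\end{equation}
By monotonicity in $\Lambda$, the limits defining $\rho$ and $f$ exist, $\rho$ is non-decreasing, and $f(\eps)=\int_0^\eps\rho(y)\,\dd y/y$.

Integrate by parts in $h_x$ on $(0,\infty)$, and add the atom at $0$, where $\partial_xH=-F_x$. This gives the basic identity
\begin{equation}\label{e:force}
\mu(G\,\partial_xH)=\mu(\partial_xG;\,h_x>0)+q_x\,\mu^x\big((1-\eps F_x)G\big).
\end{equation}
In particular, the force at $x$ is
\[
\pi_x:=\mu(\partial_xH)=q_x\big(1-\eps\mu^x(F_x)\big).
\]
If $\Lambda\subset B_n$, then $\Lambda\subset x+B_{n+1}$, and so $\pi_x\ge q_xd_{n+1}(\eps)$. Define
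\[
w_n(\eps)=\int_0^\eps\frac{\dd y}{d_{n+1}(y)}
\]
if $d_{n+1}>0$ on $[0,\eps]$, and $w_n(\eps)=\infty$ otherwise.

\begin{proposition}\label{p:comp}
If $\Lambda\subset B_n$, then $\mu^0_\Lambda-w_n(\eps)\preceq\mu^\eps_\Lambda\preceq\mu^0_\Lambda$.
\end{proposition}

\begin{proof}
Let $G$ be smooth, non-decreasing and bounded, with bounded gradient. Since $F_x$ is increasing, \eqref{e:force} and FKG under $\mu^x$ give
\begin{equation}\label{e:cov}
\Cov(G,\partial_xH)\le\mu(\partial_xG)-\pi_x\big(\mu(G)-\mu^x(G)\big).
\end{equation}
Sum over $x\in\Lambda$. The function $\sum_{x\in\Lambda}\partial_xH=\sum_{x\in\Lambda}\sum_{y\notin\Lambda,\,y\sim x}V'(h_x)$ is increasing, so the left sides have a non-negative sum. With~\eqref{e:deps} we obtain
\[
-d_{n+1}(\eps)\,\partial_\eps\,\mu(G)\le\sum_x\mu(\partial_xG).
\]
Hence $\eps\mapsto\mu^\eps_\Lambda\big(G(h+w_n(\eps))\big)$ is non-decreasing. This is the first relation, and the second is monotonicity in $\eps$.
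\end{proof}

\subsection{Influence of the boundary on a contact}
\begin{proposition}\label{p:rec}
Fix $K$. Suppose that $w_n(\eps)\le K\log n$ for all $n\ge2$. Let $k$ be large and $l_0=k^{25/24}$. Let $G$ be a non-decreasing function of $h|_{B_k}$ with $0\le G\le K(1+\max_{B_k}h)^K$. Put
\[
G_n=\nu^\eps_n(G),\qquad\beta_l=2l(G_{2l}-G_l),\qquad U=1+\max_{k\le l\le2l_0}\beta_l .
\]
Then for $l_0\le l\le n$ we have $\beta_l\le CU$ and $G_\infty-G_n=(\beta_l+O(Ul^{-c}))/n$.
\end{proposition}

\begin{proof}
Let $l\ge l_0$ and $s=l^{24/25}\ge k$. Truncating $G$ at a large power of $s$ changes $G_n$ negligibly for $n\le s^2$. Let $\widetilde G$ be the conditional mean of the truncated $G$ given the field off $B_s$, minus its value at the zero configuration. This is a non-negative, non-decreasing function of the field on the outer boundary of $B_s$, and it does not depend on $n$. Extend it to all configurations by taking positive parts.

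Apply Propositions~\ref{p:core} and~\ref{p:comp} to $\widetilde G$, divided by a power of $s$. Up to negligible terms,
\[
G_n-G_s=\big(1+O(s^{-1/12})\big)\Psi(1-s/n),\qquad l\le n\le4l,
\]
where $\Psi$ is the function associated with $\widetilde G$. Expand $\Psi$ around $1$ using~\eqref{e:Psi}, and note that $(s/l)^2=s^{-1/12}$. For $n,n'\in[l,4l]$ we obtain
\[
G_{n'}-G_n=s\Psi'(1)\Big(\frac1n-\frac1{n'}\Big)+O\Big(\frac{s^2\log^4s}{l^2}(G_l-G_s)+l^{-2}\Big).
\]
Let $U_l=1+\max_{k\le j\le l}\beta_j$. A dyadic sum gives $G_l-G_s\le U_l/s$, so the error above is $O(U_ll^{-1-c})$. Taking $(n,n')=(j,2j)$ shows that $\beta_j=s\Psi'(1)+O(U_ll^{-c})$ for $l\le j\le2l$. Hence $U_{2l}\le(1+Cl^{-c})U_l$, and therefore $\sup_lU_l\le CU$. It follows that $|\beta_j-\beta_l|\le CUl^{-c}$ for all $j\ge l$. Finally, $G_\infty-G_n=\sum_{i\ge0}\beta_{2^in}/(2^{i+1}n)$.
\end{proof}

The proposition applies at $\eps=0$, and so $\nu^0_n$ increases to a limit $\nu^0_\infty$. By domination, $\nu_n^\eps$ increases to a limit $\nu_\infty^\eps$ for every $\eps$. Finite-volume measures are continuous in total variation in their boundary conditions. So $\nu^\eps_\infty$ is a Gibbs measure on $\Z^2\setminus\{0\}$, and the convergence holds locally in total variation. We extend~\eqref{e:defs} to $n=\infty$.

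\begin{corollary}\label{c:nu}
{\rm(a)} Under $\nu^0_\infty$, every moment of $\max_{B_k}h$ grows at most polynomially in $k$. In particular $S_\infty(0)<\infty$. Moreover, $\nu^0_\infty(h_x)\le(\alpha+o(1))\fa(x)$ as $x\to\infty$.

{\rm(b)} If $w_n(\eps)=O(\log n)$, then $n(S_\infty(\eps)-S_n(\eps))$ has a limit in $(0,\infty)$.
\end{corollary}

\begin{proof}
(a) For the moments, take $G$ to be a power of $\max_{B_k}h$, so that $U\le k^C$. Next take $G=h_x$ and $k=\lfloor\fa(x)\rfloor+1$. Proposition~\ref{p:core}, applied to a truncation of $h_x^+$, gives $G_n\le(\alpha+o(1))k$ for $n\le(k-1)^2$. Thus $U\le Ckl_0$, and $G_\infty-G_{(k-1)^2}=o(k)$.

(b) The limit exists by Proposition~\ref{p:rec} with $G=F_0$. To see that it is positive, fix a large $k$. Let $\bar h$ be the average of $h$ over the outer boundary of $B_{k-1}$, and let $G=\min\{1,(\bar h-\alpha k)^+/\sqrt k\}$. The corresponding average of $\psi$ is centered, with bounded variance. By Propositions~\ref{p:core} and~\ref{p:comp},
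\[
G_n=\rE\min\big\{1,\sqrt{1-k/n}\,\mathcal R\big\}+O(k^{-1/12}),\qquad2k\le n\le4l_0 .
\]
Hence $U\le Ck$ and $\beta_{l_0}\ge ck$. For large $k$, Proposition~\ref{p:rec} gives $\liminf n(G_\infty-G_n)>0$.

Let $\widetilde F$ be the conditional mean of $F_0$ given the field on the outer boundary of $B_{k-1}$. Its derivative in $h_z$ is the sum of $\Cov(F_0,V'(h_x-h_z))$ over the neighbors $x\in B_{k-1}$ of $z$. This derivative is continuous, and it is strictly positive. Indeed, by FKG, each covariance is at least the mean conditional covariance given the field off a shortest path in $B_{k-1}\setminus\{0\}$ from $x$ to the neighbors of the origin. Along that path, the field is a Markov chain with strictly increasing kernels.

The gradient of $G$ is bounded, and has compact support among non-negative configurations. So $\widetilde F-c'G$ is non-decreasing for some $c'>0$, and $S_\infty-S_n\ge c'(G_\infty-G_n)$.
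\end{proof}

\subsection{A lower bound on the free energy}
\begin{lemma}\label{l:f}
We have $d_n(\eps)\ge0$ for all $n$ and $\eps$. For $\delta\in(0,1)$ there is $C_\delta$ such that, for $\eps\in[\delta,1/\delta]$ and $n\ge C_\delta$,
\[
f\big(\eps+C_\delta(d_n(\eps)+e^{-\delta n/2})\big)\ge e^{-(4\pi+2\delta)n}.
\]
\end{lemma}

\begin{proof}
Let $\eps>0$. Tilt the wetting measures by $e^{-\lambda\Sigma}$, where $\Sigma=\sum_xh_x$ and $0<\lambda<1/2$. The tilted measures still increase with $\Lambda$. Let $m(\lambda)$, $q(\lambda)$ and $S(\lambda)$ be the limits of $\mu(h_0)$, $q_0$ and $\mu(F_0\mid h_0=0)$ as $\Lambda\uparrow\Z^2$. Then
\[
\Gamma(\lambda):=-\lim_N|\Lambda_N|^{-1}\log\mu^\eps_{\Lambda_N}(e^{-\lambda\Sigma})=\int_0^\lambda m(y)\,\dd y\le C_\delta\lambda\log(1/\lambda).
\]
To see the inequality, pin a grid of lines of mesh $1/\lambda$ one site at a time, always next to a site already at zero. By domination by $\nu^0_\infty$, each step has probability at least $c_\delta$. Afterwards all means are $O(\log(1/\lambda))$ by Corollary~\ref{c:nu}(a), and Jensen's inequality applies.

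In particular $m(\lambda)<\infty$. The limiting measure is translation invariant, so $\partial_0H$ has mean zero. The analog of~\eqref{e:force} gives $\lambda=q(\lambda)(1-\eps S(\lambda)+\eps\lambda)$. Also $S(\lambda)\ge S_n-\lambda\nu^\eps_n(F_0\Sigma)$. Therefore
\[
\lambda\le q(\lambda)\big(d_n+C_\delta\lambda n^Ce^{4\pi n}\big).
\]
Letting $\lambda\to0$ shows that $d_n\ge0$.

Let $\lambda_j=e^{-(4\pi+j\delta)n}$. Since $\Gamma-\lambda m=-\lambda^2(\Gamma/\lambda)'$, we have
\[
\int_{\lambda_2}^{\lambda_1}(\Gamma-\lambda m)\frac{\dd\lambda}{\lambda^2}\le\frac{\Gamma(\lambda_2)}{\lambda_2}\le C_\delta n .
\]
So some $\lambda\in[\lambda_2,\lambda_1]$ has $\Gamma-\lambda m\le C_\delta\lambda$. For $y>0$, Jensen's inequality under the tilted measure gives
\[
f(\eps e^y)-f(\eps)\ge y\eps q(\lambda)+\lambda m(\lambda)-\Gamma(\lambda)\ge\lambda\Big(\frac{y\eps}{d_n+e^{-\delta n/2}}-C_\delta\Big).
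\]
Take $y$ to be a large multiple of $d_n+e^{-\delta n/2}$.
\end{proof}

\begin{corollary}\label{c:sharp}
We have $0<\eps_c<\infty$, and $c(\eps_c-\eps)\le d_\infty(\eps)\le C(\eps_c-\eps)$ for $\eps\le\eps_c$.
\end{corollary}

\begin{proof}
In $\Lambda_N$, the total force $\sum_x\pi_x$ is a sum of $O(N)$ boundary terms, each at most $S_\infty(0)$. For $\eps>0$ it is also at least $|\Lambda_N|\rho(\eps)d_\infty(\eps)/\eps$. So $d_\infty(\eps)>0$ implies $\rho(\eps)=f(\eps)=0$, and $\eps_c\ge1/S_\infty(0)$. Lemma~\ref{l:f} gives $\eps_c<\infty$. Letting $n\to\infty$ there gives the lower bound on $d_\infty$, which is trivial for small $\eps$.

Since $S_n$ decreases in $\eps$,
\begin{equation}\label{e:lip}
d_n(\eps')\ge d_n(\eps)-(\eps'-\eps)S_\infty(0),\qquad\eps'\ge\eps,\quad n\le\infty .
\end{equation}
If $d_\infty(\eps_c)$ were positive, $f$ would thus vanish beyond $\eps_c$. So $d_\infty(\eps_c)=0$, and~\eqref{e:lip} gives the upper bound.
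\end{proof}

\subsection{The flux around a contact}
Under $\nu^\eps_n$, let $J_n(t)=S_n-\sum_{x\in B_t\setminus\{0\}}\pi_x$. This is the mean flux through the boundary of $B_t$.

\begin{lemma}\label{l:flux}
Fix $K$. As $t\to\infty$ we have $J_n(t)\to\alpha$, uniformly over $n\in[5t,\infty]$ and over $\eps\in[1/K,K]$ with $w_{5t}(\eps)\le K\log t$.
\end{lemma}

\begin{proof}
Write $\nu=\nu^\eps_n$, $\chi=\chi_{t,2t}/t$ and $\Xi=\Xi_{t,2t}/t$. Since $\pi_x\ge0$, we have $J_n(2t+1)\le\nu(\Xi)\le J_n(t-1)$. So it suffices to show that $\nu(\Xi)\to\alpha$, uniformly in finite $n\ge4t$, when $w_{4t}(\eps)=O(\log t)$.

Let $R=R(t-2,2t+2)$ and $E=\{A\cap R=\emptyset\}$. By Propositions~\ref{p:comp} and~\ref{p:core},
\[
\nu(E)\ge\nu^\eps_{4t}(E)\ge\nu^0_{4t}\big(\min\nolimits_Rh>w_{4t}(\eps)\big)\to1 .
\]
For $x\in B_n\setminus\{0\}$ we claim that $\Cov(1_E,\partial_xH)\le\eps^{-1}\nu(A\cap R=\{x\})$. If $x\notin R$, then $1_E$ does not depend on $h_x$, and this is~\eqref{e:cov}. If $x\in R$, then integration by parts shows that the right side equals $\nu(\partial_xH;E)$, and $\pi_x\ge0$. Now
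\[
\Xi=F_0-\sum_{x\in B_n\setminus\{0\}}(1-\chi_x)\partial_xH
=\sum_{x\in B_n\setminus\{0\}}\chi_x\partial_xH-\sum_{x\in B_n}\sum_{y\notin B_n,\,y\sim x}V'(h_x).
\]
Apply the claim and FKG to both expressions. We get $|\Cov(1_E,\Xi)|\le\eps^{-1}\nu(E^c)$, so $\nu(\Xi)=\nu(\Xi\mid E)+o(1)$.

Given $E$ and the field off $R$, the law is a convex measure with wall $R$. Also $\nu(\,\cdot\mid E)\preceq\nu^0_\infty$. By Lemma~\ref{l:IBP} and the moment bounds of Corollary~\ref{c:nu}(a),
\[
\nu(\Xi\mid E)=t^{-1}\nu(Y_{2t}-Y_t\mid E)+o(1).
\]
For $i\in\{t,2t\}$, \eqref{e:barrier} and Corollary~\ref{c:nu}(a) give $\nu(Y_i\mid E)=(\alpha+o(1))i$.
\end{proof}

\section{Free energy, contact density and height}\label{s:7}

\subsection{The critical point}
\begin{proposition}\label{p:crit}
We have $w_n(\eps_c)\le C\log n$ for $n\ge2$.
\end{proposition}

\begin{proof}
Let $0<\eps<\eps_c$ and $\tau=\eps_c-\eps$. Write $\nu^\eps$, $S$, $d$ for the objects with $n=\infty$, and let $A$ be the contact set off the origin. By Corollary~\ref{c:sharp}, $w_n(\eps)$ is bounded in $n$. So Lemma~\ref{l:flux} gives
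\[
d\sum_{x\ne0}q_x\le\sum_{x\ne0}\pi_x=S-\alpha .
\]
In particular $A$ is finite almost surely, and $\zeta(\eps):=1/\nu^\eps(A=\emptyset)$ is finite.

For $\eps'<\eps$, the tilt of $\nu^\eps$ by $(\eps'/\eps)^{|A|}$ equals $\nu^{\eps'}$. Indeed, it is a Gibbs measure for $\eps'$, so it dominates $\nu^{\eps'}$. It is also the limit of the tilts by $(\eps'/\eps)^{|A\cap B_t|}$, which are dominated by $\nu^{\eps'}$. So we may differentiate in $\eps$:
\[
\zeta'/\zeta=\sum_{x\ne0}q_x,\qquad S'=\sum_{x\ne0}q_x\big(\nu^\eps(F_0\mid h_x=0)-S\big).
\]
By the symmetry $y\mapsto x-y$, we may replace $F_0$ by $F_x$ here. Therefore
\[
d'=-S-\eps S'=-S+\sum_{x\ne0}\pi_x-d\sum_{x\ne0}q_x=-\alpha-d\,\zeta'/\zeta .
\]
This says that $(\log\zeta d)'=-\alpha/d$. Since $d\asymp\tau$, we conclude that $\zeta\le C\tau^{-1+c_1}$ for some $c_1\in(0,1)$.

Let $G(A)=\mu^0_{B_n\setminus(A\cup\{0\})}(F_0)$, a decreasing function of $A$. Then $S_n(\eps)=\nu^\eps_n(G(A))\le\nu^\eps(G(A))$. Moreover $\nu^\eps(F_0\mid A)\ge G(A)$, and on $\{A=\emptyset\}$ the difference is $S_\infty(0)-S_n(0)$. By Corollary~\ref{c:nu}(b) at $\eps=0$,
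\[
S_\infty(\eps)-S_n(\eps)\ge\zeta^{-1}\big(S_\infty(0)-S_n(0)\big)\ge c\tau^{1-c_1}/n .
\]
So $d_n(\eps)\ge c\tau+c\tau^{1-c_1}/n$. By~\eqref{e:lip} with small $\tau$, we get $d_n(\eps_c)>0$. Splitting the integral defining $w_n$ at $\tau=n^{-1/c_1}$ gives the claim.
\end{proof}

By Corollaries~\ref{c:nu}(b) and~\ref{c:sharp}, we may now define $\varkappa\in(0,\infty)$ and $\kappa$ by
\begin{equation}\label{e:kappa}
\lim_{n\to\infty}n\,d_n(\eps_c)=\alpha\varkappa,\qquad\kappa=4\pi\varkappa .
\end{equation}

\subsection{The near-critical window}
We now prove~\eqref{e:goal}.

\begin{proposition}\label{p:window}
Fix $\delta>0$. Let $\eps_n=\eps_c+\tau_n$ with $0\le\tau_n\le2\varkappa/n$, and suppose that $d_{n+1}\ge\delta/n$ on $[\eps_c,\eps_n]$. Then $d_{n+1}(\eps_n)=\alpha(\varkappa/n-\tau_n)+o(1/n)$.
\end{proposition}

\begin{proof}
For $2\le k\le n$ we have $w_k(\eps_n)\le w_k(\eps_c)+2\varkappa/\delta=O(\log k)$. Put $s=n/6$. For $\eps\in[\eps_c,\eps_n]$, let $\nu^{[\eps]}$ be the wetting measure on $B_n\setminus\{0\}$ with parameter $\eps$ in $B_s$ and $\eps_n$ elsewhere.

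The four measures $\nu^{\eps_n}_n$, $\nu^{\eps_n}_{n+1}$, $\nu^{\eps_c}_n$ and $\nu^{[\eps_c]}$ all lie between $\nu^0_n-w_n(\eps_n)$ and $\nu^0_{n+1}$. The first two have the same conditional laws in $B_s$, and so do the last two. By~\eqref{e:lip} and Lemma~\ref{l:f}, $S_n(\eps_c)-S_s(\eps_c)\le d_s(\eps_c)/\eps_c=O(1/n)$. Likewise $S_n(\eps_n)-S_s(\eps_n)=O(1/n)$: the recursion in the proof of Proposition~\ref{p:rec}, run with $G=F_0$ and $\eps=\eps_n$ for $l\le n/4$, involves only $w_k(\eps_n)$ with $k\le n$.

As in that proof, apply Proposition~\ref{p:core} to the conditional mean of $F_0$ given the field off $B_s$, minus $S_s$. The relative error is $O(s^{-1/12})$, and so
\begin{equation}\label{e:outer}
S_{n+1}(\eps_n)=S_n(\eps_n)+o(1/n),\qquad\nu^{[\eps_c]}(F_0)=S_n(\eps_c)+o(1/n).
\end{equation}

Next, as in~\eqref{e:deps}, and with $q_x$ taken under $\nu^{[\eps]}$,
\[
-\partial_\eps\,\nu^{[\eps]}(F_0)=\sum_{x\in B_s\setminus\{0\}}D_x,\qquad D_x=q_x\big(\nu^{[\eps]}(F_0)-\nu^{[\eps]}(F_0\mid h_x=0)\big)\ge0 .
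\]
For fixed $k$ we have $\nu_k^{\eps_n}\preceq\nu^{[\eps]}\preceq\nu_\infty^{\eps_c}$, also after conditioning on $h_x=0$. Since $S_\infty(\eps_c)=1/\eps_c$, for fixed $x$ the term $D_x$ tends to $\pi_x/\eps_c$, computed under $\nu^{\eps_c}_\infty$. The convergence is uniform in $\eps$. By Lemma~\ref{l:flux}, these limits sum to $(1/\eps_c-\alpha)/\eps_c$.

To control the tail of the sum, let primes refer to $\nu'=\nu^{\eps_n}_{n-1}$. We have $q_x\le2q_x'$ and $\nu^{[\eps]}(F_0)\le1/\eps_c$. Since $x+B_{n-1}\subset B_n$, the symmetry $y\mapsto x-y$ gives $\nu^{[\eps]}(F_0\mid h_x=0)\ge\nu'(F_x\mid h_x=0)$. Hence
\[
D_x\le C(\pi_x'+\tau_nq'_x)\le C_\delta\pi_x',
\]
where we used $\pi'_x\ge q_x'\delta/n$. By Lemma~\ref{l:flux}, $\sum_{x\in R(t,s)}\pi'_x=J_{n-1}(t)-J_{n-1}(s)$ tends to zero as $n\to\infty$ and then $t\to\infty$.

Integrating over $\eps$ and using~\eqref{e:outer}, we get
\[
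\eps_c\big(S_n(\eps_c)-S_{n+1}(\eps_n)\big)=(1/\eps_c-\alpha)\tau_n+o(1/n).
\]
In particular $S_{n+1}(\eps_n)\to1/\eps_c$, and so $d_{n+1}(\eps_n)=d_n(\eps_c)-\alpha\tau_n+o(1/n)$. Now use~\eqref{e:kappa}.
\end{proof}

Fix $\delta\in(0,\varkappa)$. For large $n$, let $\tau_n$ be the largest $\tau\le2\varkappa/n$ such that $d_{n+1}\ge\delta/n$ on $[\eps_c,\eps_c+\tau]$. Proposition~\ref{p:window} excludes $\tau_n=2\varkappa/n$. By continuity, and the proposition again,
\begin{equation}\label{e:taun}
d_{n+1}(\eps_c+\tau_n)=\delta/n,\qquad n\tau_n\to\varkappa-\delta/\alpha .
\end{equation}
Since $\alpha>1$, it follows that for large $n$,
\begin{equation}\label{e:wn}
w_n(\eps_c+\tau)\le C_\delta\log n\qquad\text{whenever }\tau\le(\varkappa-\delta)/n .
\end{equation}

\subsection{Proofs of the main theorems}
Under $\mu^0_{B_n}$, the density of $h_0$ is log-concave. At $0+$ it has value $\pi_0$ and logarithmic derivative $S_n(0)\le C$. Hence $\mu^0_{B_n}(h_0\le w)\le\pi_0we^{Cw}$. Propositions~\ref{p:height} and~\ref{p:comp} now give
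\begin{equation}\label{e:final}
\mu^\eps_{B_n}(h_0=0)\le n^Ce^{Cw_n(\eps)-4\pi n},\qquad\mu^\eps_{B_n}(h_0)\ge\alpha n-C\log^4n-w_n(\eps).
\end{equation}
The box $\Lambda_N$ lies between two discs $B_n$ with $n=\frac1{2\pi}\log N+O(1)$, and then $\alpha n=2\sqrt g\log N+O(1)$.

\begin{proof}[Proof of Theorem~\ref{t:3}]
For $\eps\le\eps_c$, Proposition~\ref{p:crit} gives $w_n(\eps)\le C\log n$. Corollary~\ref{c:sharp} gives $w_n(\eps)\le C\log(2+1/(\eps_c-\eps))$. Apply Proposition~\ref{p:comp}, \eqref{e:final} and the upper bound in Proposition~\ref{p:height}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
Corollary~\ref{c:sharp} gives $0<\eps_c<\infty$. Take $n=\lfloor(\varkappa-\delta)/\tau\rfloor$ in~\eqref{e:wn} and~\eqref{e:final}, and then let $\delta\downarrow0$. We obtain
\[
\limsup_{\tau\downarrow0}\tau\log\rho(\eps_c+\tau)\le-\kappa .
\]
Conversely, fix a small $\delta'>0$, and then $\delta$ with $2C_{\delta'}\delta\le\delta'$, where $C_{\delta'}$ is from Lemma~\ref{l:f}. That lemma and~\eqref{e:taun} give, for large $n$,
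\[
f\big(\eps_c+(\varkappa+\delta')/n\big)\ge e^{-(4\pi+2\delta')(n+1)}.
\]
Since $f$ is non-decreasing, $\liminf_{\tau\downarrow0}\tau\log f(\eps_c+\tau)\ge-\kappa$. Both limits follow, because $f(\eps_c+\tau)\le\tau\rho(\eps_c+\tau)/\eps_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
Note that $\alpha\varkappa=\sqrt g\,\kappa$. For the lower bound, use~\eqref{e:wn} and~\eqref{e:final} with the largest $n\le(\varkappa-\delta)/\tau$ such that $B_n\subset\Lambda_N$. The upper bound $(2\sqrt g+o(1))\log N$ follows from Proposition~\ref{p:height}.

For the other upper bound, we claim that
\begin{equation}\label{e:void}
\mu^\eps_\Lambda(A\cap\Lambda_L=\emptyset)\le e^{-f(\eps)|\Lambda_L|}\qquad\text{for all finite }\Lambda\supset\Lambda_L .
\end{equation}
Tile a large box by translates of $\Lambda_L$. By FKG, the probability $Z^0/Z^\eps$ that this box has no contact is at least the product of the corresponding probabilities for the tiles. For tiles far from the boundary, the factor is at least the left side of~\eqref{e:void}. For the others it is bounded below. Letting the box grow proves the claim.

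Let $y$ be the point of $A\cup\Lambda_N^c$ nearest to the origin. Given $A$, the field is dominated by the translate of $\nu^0_\infty$ centered at $y$. By Corollary~\ref{c:nu}(a), the conditional mean of $h_0$ is at most $(\alpha+\delta)\fa(y)+C_\delta$. By~\eqref{e:void} and Theorem~\ref{t:1}, the mean of $\fa(y)$ is at most
\[
\frac1{4\pi}\log\frac1{f(\eps_c+\tau)}+C=\frac{\varkappa+o(1)}\tau,
\]
uniformly in $N$. This completes the proof.
\end{proof}

\end{document}
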